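# The Segal conjecture with arbitrary finite coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act, homotopy coherently but otherwise arbitrarily, on a finite $p$-complete spectrum $X$. We prove that the proper Tate construction $X^{\tau G}$ is again finite. In particular $X^{hG}$ is bounded below and of finite type. For cyclic $p$-groups we classify all such actions modulo free ones, and we classify their thick tensor ideals. For $C_p\times C_p$ we show that every tame cover of $\mathbb P^1\smallsetminus\mathbb P^1(\mathbb F_p)$ gives an action on a finite spectrum. The main tool is an isomorphism that turns Steenrod modules over the localized cohomology of an elementary abelian group into $D$-modules.

## 1. Introduction

Fix a prime $p$, put $k=\mathbb F_p$, and let $\mathbb S$ be the $p$-complete sphere. Call a $p$-complete spectrum *finite* if it is bounded below and its total mod $p$ homology is finite-dimensional. Equivalently, it is a perfect $\mathbb S$-module. For a finite group $G$, put
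$$\mathcal B(G)=\operatorname{Fun}(BG,\{\text{finite $p$-complete spectra}\}).$$
These are the dualizable objects among $p$-complete Borel $G$-spectra. Write $bX$ for the Borel-complete genuine $G$-spectrum attached to $X$, and $X^{\tau G}=\Phi^G(bX)$ for the proper Tate construction. For $G=C_p$ this is $X^{tC_p}$.

Kondyrev, Mazel-Gee and Shah [KMS] proved that an object of a stratified category is dualizable exactly when its strata are dualizable and satisfy projection formulas. For genuine $G$-spectra and cyclotomic spectra, the strata are Borel categories and the gluing functors are Tate constructions. Their criterion therefore leaves two questions. What are the objects of $\mathcal B(G)$, and what does the Tate construction do to them?

### Previous results

The Segal conjecture was proved by Lin and Gunawardena for $C_p$, by Adams–Gunawardena–Miller for elementary abelian groups, and by Carlsson in general [LDMA, AGM, Ca]. It computes $X^{\tau G}$ when $X$ underlies a finite *genuine* $G$-spectrum.

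It has since been extended in two directions:

- to smash powers of bounded below spectra, by Lunøe-Nielsen–Rognes, Nikolaus–Scholze, Bergsaker–Rognes and Nikolaus [LNR, NS, BR, N2];
- to trivial actions on a large class of infinite spectra, by Burklund–Subramanian and Subramanian [BuS, Su].

These results do not cover general objects of $\mathcal B(G)$. Already for $C_p$, the $p$-adic multiples of a representation give actions on $\mathbb S$ that are not genuine. Krause [Kr] showed that the stable module categories of the sphere govern the gluing of finite genuine spectra, and noted that they are difficult to understand. I know of no earlier finiteness theorem or classification for $\mathcal B(G)$, even for $G=C_p$.

### New results

**Theorem A.** *For every finite group $G$ and every $X\in\mathcal B(G)$, the spectrum $X^{\tau G}$ is finite. Hence $X^{hG}$ has a finite filtration whose layers $(X^{\tau K})_{hW_GK}$ are homotopy orbits of finite spectra. In particular $X^{hG}$, $X^{tG}$ and all mapping spectra in $\mathcal B(G)$ are bounded below, with homotopy groups finitely generated over $\mathbb Z_p$.*

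Thus $bX$ always satisfies the stratumwise half of the criterion of [KMS]. Only the projection formulas can fail.

For a $p$-group $G$, the group $\widetilde K^0(BG)$ is a $\mathbb Z_p$-module. Each class $\alpha$ in it gives an invertible object $\mathbb S^\alpha\in\mathcal B(G)$ through the $J$-homomorphism. For $X\in\mathcal B(G)$ and $K\le G$, Theorem A allows us to define
$$t_X(K)=\text{the chromatic type of }(X^\vee\otimes X)^{\tau K}\in\mathbb N\cup\{\infty\}.$$

**Theorem B.** *Let $G\neq1$ be a cyclic $p$-group, $Z$ its subgroup of order $p$, and $\lambda$ a faithful complex character. Put $T_a=\mathbb S^{a(\lambda-1)}$ for $a\in\mathbb Z_p$.*

1. *Let $a$ run through representatives of $\mathbb Z_p/\mathbb Z$. Then $(Y_a)\mapsto\bigoplus T_a\otimes Y_a$ is an equivalence*
$$\bigoplus_{a\in\mathbb Z_p/\mathbb Z}\mathcal B(G/Z)\ \simeq\ \mathcal B(G)/\operatorname{thick}(\mathbb S[G]).$$
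2. *The objects $\mathbb S[G/K]\otimes\mathbb S^\alpha$ generate $\mathcal B(G)$ as a thick subcategory.*
3. *$X$ lies in the thick tensor ideal generated by $Y$ if and only if $t_X\ge t_Y$. The functions that occur are those with $t(K)\le t(K')+1$ for all $K\le K'$. Hence $\mathcal B(G)$ has the same Balmer spectrum as the category of finite $p$-local genuine $G$-spectra.*

One consequence is that a $p$-complete cyclotomic spectrum is dualizable if and only if it is finite and its Frobenius is an equivalence (Corollary 4.3). This removes a condition from the criterion in [KMS].

In rank two there are many more actions. Let $V=C_p\times C_p$, and let $S=k[x_1,x_2]\subseteq H^*(V)$ be the polynomial subring defined in §2.1, so that $\operatorname{Proj}S=\mathbb P^1$.

**Theorem C.** *Let $\pi\colon C\to\mathbb P^1$ be a finite, tamely ramified map of smooth projective curves over $k$, étale outside $\mathbb P^1(\mathbb F_p)$. The module*
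$$M_C=H^*(V)\otimes_S\bigoplus_nH^0(C,\pi^*\mathcal O(n))$$
*has a canonical Steenrod action. For all large $d$ there is an $X\in\mathcal B(V)$ with $H^*(X_{hV})\cong M_C^{\ge d}$, compatibly with the actions of $H^*(V)$ and of the Steenrod algebra.*

*Consequently, $\mathcal B(V)$ is not generated as a thick subcategory by invertible objects and objects induced from proper subgroups.*

By the tame Belyi theorem (see [SY]), Theorem C applies to a model of every smooth projective curve over $\overline{\mathbb F}_p$. I do not determine the thick tensor ideals for noncyclic groups.

### Method and credits

Let $B$ be the cohomology of an elementary abelian group with its Euler classes inverted, $A$ the Steenrod algebra, and $D$ the ring of differential operators on $B$. We prove that the smash product $B\#A$ is isomorphic to $D\otimes A$. This reduces an Adams $E_2$-term to the coinvariants of a $D$-module, which we bound by a growth argument.

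The isomorphism uses the Dickson–Mùi polynomials that underlie the Singer construction. In rank one with trivial coefficients, the argument is close in spirit to the descent proofs of the Segal conjecture in [HW, N1]. The growth argument is modelled on Bernstein's, in the characteristic $p$ form due to Bavula and Lyubeznik (see [Ly]). The passage to general groups adapts Carlsson's induction. The proof of Theorem A does not use the Segal conjecture.

## 2. Steenrod operations and differential operators

### 2.1 Setup

Modules are cohomologically $\mathbb Z$-graded, test rings $R$ are graded-commutative $k$-algebras, and the Koszul sign rule is in force. We write $\operatorname{Ext}^{s,t}(M,N)=\operatorname{Ext}^s(M,\Sigma^tN)$ and call $t-s$ the *stem*. Over a connected graded algebra, minimal resolutions give the following bound.

> **(2.1)** If $M$ lies in degrees $\ge a$ and $N$ in degrees $\le b$, then $\operatorname{Ext}(M,N)$ lies in stems $\ge a-b$.

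Let $V$ be elementary abelian of rank $r\ge1$. Put $H=H^*(V;k)$ and $S=k[x_1,\dots,x_r]$. For odd $p$ we have $H=S\otimes\Lambda(y_1,\dots,y_r)$, with $|y_j|=1$ and $x_j=\beta y_j$. For $p=2$ we have $H=S$ with $|x_j|=1$, and everything involving $y$ below is to be omitted.

The Moore determinant $\Delta=\det(x_j^{p^{i-1}})$ is a product of nonzero linear forms, one from each line. Put
$$B=H[\Delta^{-1}],\qquad U(R)=\operatorname{Hom}(B,R).$$
A point $u\in U(R)$ is an $r$-tuple of pairs $u_j=(u(x_j),u(y_j))$ with $u(\Delta)$ invertible.

An *$H$–$A$-module* is an $H$-module with an $A$-action satisfying the Cartan formula. We impose no instability condition. Such a structure extends uniquely to localizations. We define $B$–$A$-modules in the same way. They are the modules over the smash product $B\#A$.

Let $\widehat\Gamma(R)$ be the group, under composition, of degree-preserving additive power series maps
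$$\gamma(x,y)=\Big(x+\sum_{i\ge1}a_ix^{p^i},\ \ y+\sum_{i\ge0}b_ix^{p^i}\Big),\qquad a_i,b_i\in R.$$
Let $\Gamma(R)$ be the subgroup in which the $a_i,b_i$ are nilpotent and almost all zero.

By Milnor's theorem [Mi], $\widehat\Gamma$ is the spectrum of the dual Steenrod algebra. A point $\gamma\in\Gamma(R)$ kills almost all monomials, so it defines an element $\gamma^*\in R\otimes A$. In this way $A$-modules are the same as right representations of $\Gamma$. The action on a finite-dimensional $A$-module extends to $\widehat\Gamma$. The action on $B$ comes from $(\gamma u)_j=\gamma(u_j)$.

Let $D$ be the ring of differential operators on $B$. It is free, as a left or right $B$-module, on the operators $\partial^\alpha$ defined by Taylor's formula
$$b(u+\varepsilon)=\sum_\alpha\varepsilon^\alpha(\partial^\alpha b)(u).$$
These are the products of divided-power derivatives in the $x_j$ and of distinct operators $\partial/\partial y_j$.

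For a $B$-module $M$, put $M_u=R\otimes_{u,B}M$. Consider a groupoid with objects $U(R)$, functorial in $R$. A *representation* of it is a $B$-module $M$ with an $R$-linear isomorphism $M_{u'}\to M_u$ for each arrow $u\to u'$, compatible with composition and change of $R$. We use two groupoids.

- In $\mathcal G$, the arrows $u\to u'$ are the $\gamma\in\Gamma(R)$ with $\gamma u=u'$. Its representations are the $B$–$A$-modules. The arrow $\gamma$ sends $1\otimes m$ to $\gamma^*m$, and the Cartan formula says that this is well defined.
- In $\mathcal P$, there is one arrow $u\to u+\varepsilon$ for each nilpotent $\varepsilon$. Its representations are the $D$-modules, the arrow sending $1\otimes m$ to $\sum\varepsilon^\alpha\otimes\partial^\alpha m$. This is Grothendieck's description of $D$-modules by stratifications [BO, §2].

### 2.2 The splitting

For $u\in U(R)$ there is a unique element
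$$\varphi_u(x,y)=\Big(x+\sum_{i=1}^rc_ix^{p^i},\ \ y+\sum_{i=0}^{r-1}d_ix^{p^i}\Big)\in\widehat\Gamma(R)$$
that sends every $u_j$ to $0$. Indeed, the two linear systems for the coefficients have determinants $u(\Delta)^p$ and $u(\Delta)$. By Cramer's rule, $c_r=\pm u(\Delta)^{1-p}$ is a unit.

**Theorem 2.1.** *The assignment*
$$(\gamma\colon u\to u')\ \longmapsto\ \big(u\to u',\ \varphi_{u'}\gamma\varphi_u^{-1}\big)$$
*is an isomorphism $\mathcal G\cong\mathcal P\times\Gamma$. Hence $B\#A\cong D\otimes A$ as algebras under $B$.*

*Proof.* The formula respects composition. Fix $u,u'$ congruent modulo a nilpotent ideal $I$, and write $\varphi=\varphi_u$ and $\varphi'=\varphi_{u'}$. Then $\varphi\equiv\varphi'$ modulo $I$. Suppose that $\gamma,g\in\widehat\Gamma(R)$ satisfy $\varphi'\gamma=g\varphi$. We must show that $g\in\Gamma(R)$ if and only if $\gamma\in\Gamma(R)$ and $\gamma u=u'$.

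Suppose $g\in\Gamma(R)$, and enlarge $I$ so that $g\equiv\mathrm{id}$. Then $g\varphi=\varphi'+h$, where $h$ is a pair of additive polynomials in $x$ with coefficients in $I$. By additivity, $\gamma=\mathrm{id}+\varphi'^{-1}h$. Since $I$ is nilpotent, $\varphi'^{-1}h$ is polynomial with coefficients in $I$. Thus $\gamma\in\Gamma(R)$. Moreover
$$\varphi'(\gamma u_j-u'_j)=g\varphi(u_j)=0.$$
The point $\gamma u_j-u'_j$ is nilpotent, so we may apply $\varphi'^{-1}$ and conclude that it vanishes.

Conversely, suppose $\gamma\in\Gamma(R)$ and $\gamma u=u'$, and enlarge $I$ so that $\gamma\equiv\mathrm{id}$. Then $g\equiv\mathrm{id}$ modulo $I$, and it remains to see that $g$ is polynomial. The two components of $\varphi'\gamma-\varphi$ are additive polynomials in $x$ that vanish at every $u(x_j)$. Let $\varphi_1(x)$ be the first component of $\varphi$. Since $c_r$ is a unit, division with remainder writes each of them as $q_i\circ\varphi_1$ plus an additive polynomial of degree $<p^r$. The remainder vanishes at every $u(x_j)$, so it is zero because $u(\Delta)$ is a unit. Hence $g=\mathrm{id}+(q_1,q_2)$.

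Finally, the representations of $\mathcal P\times\Gamma$ are the $D\otimes A$-modules. The resulting equivalence of module categories is the identity on underlying $B$-modules, so it gives the isomorphism of algebras. ∎

Thus a $B$–$A$-module is a $D$-module with a commuting action of $A$. We call this the *second action*. Unlike the original action, it is $B$-linear. It is trivial exactly when the effect of $\gamma\colon u\to u'$ depends only on $u$ and $u'$. This holds, for example, for $B$ itself.

### 2.3 Coinvariants

For a $B$–$A$-module $M$, put
$$\textstyle\int M=M\big/\sum_{\alpha\ne0}\partial^\alpha M.$$
This is an $A$-module through the second action. Write $[m]$ for the class of $m$. For multi-indices $\alpha,\mu\in\mathbb N^r$ in the $x$-variables, the Leibniz rule gives integration by parts:
$$[x^\mu\partial^\alpha m]=(-1)^{|\alpha|}\binom\mu\alpha[x^{\mu-\alpha}m].\tag{2.2}$$
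The right side is zero unless $\alpha\le\mu$.

We also use the residue $\operatorname{Res}\colon H[(x_1\cdots x_r)^{-1}]\to k$, the coefficient of $y_1\cdots y_r/x_1\cdots x_r$. It is $A$-invariant. By the Cartan formula it suffices to check this for $r=1$. In that case $yx^{-1}$ is not hit by a Bockstein, and
$$P^i\big(yx^{-1-i(p-1)}\big)=\pm\binom{pi}{i}yx^{-1}=0\qquad(i>0).$$
For $p=2$ the same formula holds with $\mathrm{Sq}^i$ in place of $P^i$.

**Proposition 2.2.** *The functor $\int$ is exact. For every $B$–$A$-module $M$ and finite-dimensional $A$-module $N$,*
$$\operatorname{Ext}_A(M\otimes N,k)\cong\operatorname{Ext}_A\big((\textstyle\int M)\otimes N,k\big).$$

*Proof.* Let $\mathfrak d=\bigoplus_{\alpha\ne0}\partial^\alpha B$, a right ideal of $D$. The quotient $\omega=D/\mathfrak d$ is free of rank one over $B$, and $\int M=\omega\otimes_DM$.

*Exactness.* The ring $B$ is finite free over $B_{(n)}=k[x_1^{p^n},\dots,x_r^{p^n}][\Delta^{-p^n}]$. The ring $D$ is the increasing union of the matrix algebras $D_n=\operatorname{End}_{B_{(n)}}(B)$. Since $\omega$ is free over $B_{(n)}$, it is projective over $D_n$ by Morita theory. So $\int=\operatorname{colim}_n\omega\otimes_{D_n}(-)$ is exact.

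*The case $N=k$.* Let $\theta$ lie in the augmentation ideal $A^+$. By Taylor's formula, $\theta$ acts on $H$ and its localizations as a differential operator $\sum\partial^\alpha c_\alpha$ with $c_\alpha\in H$. The residue kills the images of $\theta$ and of each $\partial^\alpha$ with $\alpha\neq0$. Thus $\operatorname{Res}(c_0b)=0$ for all $b$, and so $c_0=0$.

The composite $B\#A\cong D\otimes A\to D$ is the action on $B$. It therefore carries the original $A^+$ into $\mathfrak d$, and induces a map of right $B\#A$-modules
$$k\otimes_A(B\#A)\longrightarrow\omega.$$
Both sides are free right $B$-modules on the class of $1$, so this is an isomorphism. The second copy of $A$ acts trivially on $\omega$. Hence, naturally in $M$,
$$k\otimes_AM\cong k\otimes_A\textstyle\int M.$$

Let $F_\bullet\to M$ be a free $B\#A$-resolution. It is also a free $A$-resolution. Since $\int$ is exact and $\int(D\otimes A)=\omega\otimes A$, the complex $\int F_\bullet$ is a free $A$-resolution of $\int M$. The last display identifies $\operatorname{Hom}_A(F_\bullet,k)$ with $\operatorname{Hom}_A(\int F_\bullet,k)$.

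*General $N$.* An arrow $\gamma=\varphi_{u'}^{-1}g\varphi_u$ acts on $M\otimes N$ by $\gamma^*\otimes\gamma^*$. Since $N$ is finite-dimensional, $\varphi_u$ acts on $R\otimes N$, naturally in $u$. Conjugation by these automorphisms changes the action into $\gamma^*\otimes g^*$. For this new action, $D$ acts on $M$ alone and the second action is diagonal. So $\int(M\otimes N)\cong(\int M)\otimes N$, and the previous case applies. ∎

### 2.4 Finiteness

**Theorem 2.3.** *Let $M^0$ be an $H$–$A$-module that is finitely generated over $H$, and let $M=M^0[\Delta^{-1}]$. Then $\int M$ is finite-dimensional.*

*Proof.* We may replace $M^0$ by its image in $M$.

*Step 1: reduction to trivial second action.* A nonzero $D$-stable ideal of $B$ contains a nonzero element of $H$. Applying $\partial^\alpha$, for $\alpha$ a maximal exponent of that element, shows that the ideal contains $1$.

The annihilator of a $D$-module is $D$-stable. Indeed, by Morita theory the module has the form $B\otimes_{B_{(n)}}M_n$ for each $n$, so its annihilator is extended from $B_{(n)}$. It follows that a nonzero $D$-module that is finitely generated over $B$ is faithful, and hence has positive rank over $S$. Thus $M$ has finite length $l$ over $D$.

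The algebra $A$ is a union of finite-dimensional subalgebras, and their augmentation ideals are nilpotent. Therefore $(A^+)^lM=0$ for the second action. The submodules $(A^+)^iM$ filter $M$ with quotients on which the second action is trivial. Intersecting with $M^0$ shows that these quotients satisfy the hypothesis of the theorem. Since $\int$ is exact, we may assume that the second action on $M$ is trivial.

*Step 2: a bound on poles.* Let $u$ be the tautological point over $B[\varepsilon_1,\dots,\varepsilon_r]/(\varepsilon)^N$, where $|\varepsilon_j|=|x_j|$. Solve
$$\sum_{i=1}^ra_ix_j^{p^i}=\varepsilon_j\qquad(1\le j\le r).$$
The $a_i$ are linear forms in the $\varepsilon_j$ with coefficients in $\Delta^{-p}S$. The element $\gamma=(x+\sum a_ix^{p^i},y)$ moves $u$ to $u+\varepsilon$. Because the second action is trivial,
$$\sum_{\alpha\in\mathbb N^r}\varepsilon^\alpha\partial^\alpha m=\sum_{\nu\in\mathbb N^r}a^\nu P^\nu m,$$
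where the $P^\nu\in A$ are Milnor basis elements.

Each $\Delta^{-c}M^0$ is $A$-stable, since $\Delta$ is a product of linear forms. Comparing coefficients of $\varepsilon^\alpha$ gives
$$\partial^\alpha(\Delta^{-c}M^0)\subseteq\Delta^{-c-p|\alpha|}M^0.\tag{2.3}$$

*Step 3: counting.* Let $m_1,\dots,m_d\in M$ be homogeneous elements whose classes in $\int M$ are linearly independent. Then all the elements $\partial^\alpha m_i$, for $\alpha\in\mathbb N^r$, are linearly independent. To see this, suppose there is a nontrivial relation, and let $\mu$ be a minimal multi-index occurring in it. Multiply by $x^\mu$ and pass to $\int M$. By (2.2), what remains is a nontrivial relation among the $[m_i]$.

Choose $c$ and $e$ such that all $m_i$ lie in $\Delta^{-c}M^0$ and have degree $\le e$. The operators $\partial^\alpha$ do not raise degree. By (2.3), the $\partial^\alpha m_i$ with $|\alpha|\le n$ therefore lie in
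$$\Delta^{-c-pn}\,(M^0)^{\le e+(c+pn)|\Delta|}.$$
There is a constant $\kappa$, depending only on $M^0$, with $\dim(M^0)^{\le t}\le\kappa t^r$ for large $t$. Hence, for large $n$,
$$d\binom{n+r}{r}\le\kappa\big(e+(c+pn)|\Delta|\big)^r.$$
Letting $n\to\infty$ gives $d\le r!\,\kappa\,(p|\Delta|)^r$. This bound does not depend on the $m_i$. ∎

## 3. Proof of Theorem A

For a $p$-group $Q\ne1$, let $\rho_Q$ be the reduced complex regular representation. For $X\in\mathcal B(Q)$, put $H_Q^*X=H^*(X_{hQ};k)$ and
$$L_QX=\lim_n\,(\mathbb S^{-n\rho_Q}\otimes X)_{hQ}.$$
The complex $k\otimes X$ has a finite filtration whose layers are shifts of the trivial $Q$-module $k$. So $H^*_QX$ is finitely generated over $H^*(Q)$. When $Q$ is elementary abelian, write
$$M(X)=(H^*_QX)[\Delta^{-1}].$$

We use the inverse limit Adams spectral sequence ([CMP]; [LNR, §2]). For a tower $(Y_n)$ of bounded below $p$-complete spectra with mod $p$ homology of finite type, it converges strongly:
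$$\operatorname{Ext}_A^{s,t}(\operatorname{colim}_nH^*Y_n,k)\ \Longrightarrow\ \pi_{t-s}\lim_nY_n.$$

**Proposition 3.1.** *If $Q$ is not elementary abelian, then $L_QX=0$. If $Q$ is elementary abelian, then $L_QX$ is finite, and $H^*(L_QX)\cong\int M(X)$ as graded vector spaces.*

*Proof.* By the Thom isomorphism, the colimit of the cohomology of the tower is $H^*_QX$ with the Euler class of $\rho_Q$ inverted.

This Euler class restricts to zero on every proper subgroup. If $Q$ is not elementary abelian, it is therefore nilpotent by Quillen's theorem [Qu], and the spectral sequence is zero.

If $Q$ is elementary abelian, the colimit is $M(X)$. The module $N=\int M(X)$ is finite-dimensional by Theorem 2.3. Say it lies in degrees $\ge-c$. For a finite spectrum $F$ with trivial action, Proposition 2.2 puts the spectral sequence for $X\otimes F$ in the form
$$\operatorname{Ext}_A^{s,t}(N\otimes H^*F,k)\ \Longrightarrow\ \pi_{t-s}(L_QX\otimes F).$$
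Taking $F=\mathbb S$ and using (2.1), we see that $L_QX$ is $(-c)$-connective.

Next let $F$ be the $m$-skeleton of a minimal $p$-complete cell structure on $H\mathbb F_p$, so that $H^*F=A/A^{>m}$. The $A$-module $N\otimes A$ is free on $N$, and its submodule $N\otimes A^{>m}$ lies in degrees $>m-c$. By (2.1), in stems $i<m-c$ the $E_2$-term is the dual of $N^i$, concentrated on the line $s=0$. In the same range, $\pi_i(L_QX\otimes F)=H_i(L_QX)$.

Letting $m\to\infty$ computes the homology of $L_QX$. This spectrum is $p$-complete and bounded below, so it is finite. ∎

*Proof of Theorem A.* Let $P$ be a Sylow $p$-subgroup of $G$. The transfer exhibits $X$ as a retract of $X\otimes\mathbb S[G/P]$, so $X^{\tau G}=0$ unless $G=P$. Assume that $G$ is a $p$-group and induct on its order. The case $G=1$ is trivial.

For a genuine $G$-spectrum $Y$, isotropy separation gives a natural finite filtration of $Y^G$ with layers $(\Phi^KY)_{hW_GK}$, one for each conjugacy class of subgroups [LMS, Ch. V]. Apply this to $Y=\mathbb S^{-n\rho}\otimes bX$, where $\rho=\rho_G$. We obtain a filtration of $(\mathbb S^{-n\rho}\otimes X)^{hG}$, natural in $n$, with layers
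$$(\mathbb S^{-n\rho^K}\otimes X^{\tau K})_{hW_GK}.$$

Pass to the limit over $n$. The limit of the total spectra is zero, because homotopy fixed points commute with limits and the transition maps are nonequivariantly null. The limits of the layers are as follows.

- For $K=G$ we have $\rho^G=0$, and the limit is $X^{\tau G}$.
- If $K$ is not normal, then $\rho^K$ has a nonzero $W_GK$-fixed vector. The transition maps are null, and the limit is zero.
- If $K$ is proper and normal, then $\rho^K=\rho_{G/K}$, and the limit is $L_{G/K}(X^{\tau K})$. By induction $X^{\tau K}\in\mathcal B(G/K)$, so this limit is finite by Proposition 3.1.

Thus the zero spectrum has a finite filtration in which one layer is $X^{\tau G}$ and all the others are finite. Hence $X^{\tau G}$ is finite.

The remaining assertions follow, for any finite $G$, from the isotropy filtration of $(bX)^G$, the norm sequence, and the formula $\operatorname{map}(X,Y)=(X^\vee\otimes Y)^{hG}$. ∎

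For $G=C_p$ there are only two layers, so the proof gives $X^{tC_p}\simeq\Sigma L_{C_p}X$.

## 4. Cyclic groups

### 4.1 Exponents

Take $r=1$ in §2. For $b\in\mathbb Z_p$, let $Bx^b$ be the free $B$-module on a symbol $x^b$ of degree zero, with
$$\gamma^*x^b=(\gamma^*x/x)^b\,x^b.$$
The second action on it is trivial, and $\partial^nx^b=\binom bnx^{-n}\cdot x^b$. Up to a shift of degree, it depends only on $b$ modulo $\mathbb Z$. The first assertion of the next lemma is a graded form of a result of Gieseker [Gi].

**Lemma 4.1.** *Every $D$-module that is finitely generated over $B$ is a finite sum of shifts of modules $Bx^b$. The space $\int Bx^b$ has dimension one if $b\in\mathbb Z$, and is zero otherwise.*

*Proof.* For odd $p$, the operators $y$ and $\partial/\partial y$ generate a matrix algebra, so $M=\Lambda(y)\otimes\ker(\partial/\partial y)$. We may therefore work over $k[x^{\pm1}]$.

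The operators $x^n\partial^n$ multiply $x^m$ by $\binom mn$. They span a copy of the algebra of locally constant functions $\mathbb Z_p\to k$. Each graded piece of $M$ is finite-dimensional, so it has a basis of simultaneous eigenvectors. Each eigenvector has eigenvalues $\binom bn$ for some $b\in\mathbb Z_p$, and generates a shift of $k[x^{\pm1}]x^b$. Taking such bases in degrees $0,\dots,|x|-1$ proves the first assertion.

For $z\in b+\mathbb Z$ we have
$$\partial^nx^{z+n}=(-1)^n\binom{-z-1}{n}x^z.$$
This vanishes for all $n>0$ exactly when $z=-1$, which proves the second assertion. ∎

For $X\in\mathcal B(C_p)$, call the classes $b\in\mathbb Z_p/\mathbb Z$ that occur in $M(X)$, with multiplicity, the *exponents* of $X$. Proposition 3.1 and the filtration of $k\otimes X$ by trivial modules give
$$\dim H_*(X^{tC_p})=\#\{\text{integral exponents}\}\le\#\{\text{exponents}\}\le\dim H_*X.\tag{4.1}$$

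### 4.2 Proof of Theorem B

Let $e\in H^2(Z)$ be the Euler class of $\lambda$. We may take $e=x$ for odd $p$, and $e=x^2$ for $p=2$. The element $\gamma^*$ multiplies the Thom class in $H^0_Z(T_a)$ by $(\gamma^*e/e)^a$. This is clear for $a\in\mathbb Z$. It follows for all $a$, because the restriction of $a(\lambda-1)$ to a finite skeleton of $BZ$ is locally constant in $a$.

So tensoring with $T_a$ translates exponents by $a$, or by $2a$ when $p=2$. Multiplication by $2$ is bijective on $\mathbb Z_2/\mathbb Z$. Put
$$F_aX=(T_{-a}\otimes X)^{tZ}\in\mathcal B(G/Z).$$
Then (4.1) has the following consequences.

- (i) $F_aX=0$ for all but finitely many classes $a\in\mathbb Z_p/\mathbb Z$.
- (ii) $T_a^{tZ}=0$ for $a\notin\mathbb Z$.
- (iii) If $F_aX=0$ for all $a$, then $M(X|_Z)=0$. Filtering $k\otimes X^\vee$ then gives $M((X^\vee\otimes X)|_Z)=0$, so $(X^\vee\otimes X)^{tZ}=0$.

We also use three known facts. Mapping spectra in $\mathcal B(G)/\operatorname{thick}(\mathbb S[G])$ are given by $(X^\vee\otimes Y)^{tG}$ [Kr, Lemma 4.2]. The unit $\mathbb S\to\mathbb S^{tZ}$ is an equivalence, by Lin and Gunawardena. Finally, for bounded below $W$ and $Z\le K\le G$,
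$$W^{tK}\simeq(W^{tZ})^{hK/Z}\tag{4.2}$$
by [NS, Lemma II.4.1].

*Parts (1) and (2).* Let $Y\in\mathcal B(G/Z)$. Since $Y$ is finite, (4.2) gives
$$(Y^\vee\otimes T_{-a}\otimes X)^{tG}\simeq(Y^\vee\otimes F_aX)^{hG/Z}.$$
So $F_a$, regarded as a functor on the quotient category, is right adjoint to $Y\mapsto T_a\otimes Y$. The unit $Y\to Y\otimes\mathbb S^{tZ}$ is an equivalence. By (ii), $F_{a'}(T_a\otimes Y)=0$ when $a-a'\notin\mathbb Z$. Hence the functor in (1) is fully faithful.

For any $X$, the sum $\bigoplus_aT_a\otimes F_aX$ is finite by (i). The cofibre of its counit map to $X$ is killed by every $F_a$. By (iii) and (4.2), this cofibre has zero endomorphism spectrum. This proves (1), and (2) follows by induction on $|G|$.

*Part (3).* Write $\langle Y\rangle$ for the thick tensor ideal generated by $Y$. For every $W$, the spectrum $(W\otimes X)^{\tau K}$ is a module over the ring $(X^\vee\otimes X)^{\tau K}$. So $t_X(K)\ge m$ if and only if $(W\otimes X)^{\tau K}$ has type $\ge m$ for all $W\in\mathcal B(G)$. The objects $X$ with this property form a thick tensor ideal. Thus $X\in\langle Y\rangle$ implies $t_X\ge t_Y$, and $t$ takes direct sums to minima.

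For the converse we induct on $|G|$. For the trivial group it is the thick subcategory theorem [HS]. Put $X'=\bigoplus_aF_aX$. By (1), the objects $X$ and $X'$ generate the same ideal modulo $\mathbb S[G]$, and
$$(X^\vee\otimes X)^{tZ}\simeq\bigoplus_a(F_aX)^\vee\otimes F_aX.\tag{4.3}$$
Formula (4.2) says that the genuine $G/Z$-spectrum $\Phi^Z(bW)$ is Borel complete. Hence $W^{\tau K}\simeq(W^{tZ})^{\tau(K/Z)}$, and therefore
$$t_X(K)=t_{X'}(K/Z)\qquad(K\ge Z).\tag{4.4}$$

Suppose $t_X\ge t_Y$. By induction $X'\in\langle Y'\rangle$, so $X\in\langle Y\oplus\mathbb S[G]\rangle$. By [HS], the inequality $t_X(1)\ge t_Y(1)$ gives $X\otimes\mathbb S[G]\in\langle Y\rangle$. Together these imply $X\otimes X\in\langle Y\rangle$. Since $X$ is a retract of $X\otimes X^\vee\otimes X$, we get $X\in\langle Y\rangle$.

Next we prove that $t_X(K)\le t_X(K')+1$ for $K\le K'$. By (4.4), induction and restriction, it suffices to treat $K=1$ and $K'=G$. Iterating (1), we can write $X\simeq\bigoplus_i\mathbb S^{\alpha_i}\otimes X_i$ modulo the ideal generated by the proper orbits, where the $X_i$ are finite spectra with trivial action. Then $t_X(G)$ is the least type of an $X_i$.

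Suppose $t_X(1)>m\ge1$, and let $E$ be Morava $E$-theory of height $m$, with trivial action. The functor $W\mapsto(E\otimes\mathbb S^{-\alpha_i}\otimes W)^{\tau G}$ kills $X$ and the ideal of proper orbits. So $E^{\tau G}\otimes X_i=0$. By the blueshift theorem of [BHN+], for a nontrivial cyclic $p$-group $G$ the finite spectra killed by $E^{\tau G}$ are exactly those of type $\ge m$. Thus $t_X(G)\ge m$, which proves the inequality.

By [BHN+], the functions satisfying these inequalities are exactly the functions $K\mapsto\operatorname{type}\Phi^KY$ for finite $p$-local genuine $G$-spectra $Y$. They classify the principal thick tensor ideals of such spectra [BaS]. By the Segal conjecture, this function equals $t$ of the $p$-completed underlying Borel spectrum of $Y$. So every such function occurs, and the two categories have isomorphic lattices of principal thick tensor ideals. This lattice determines the Balmer spectrum. ∎

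### 4.3 The projection formula

**Corollary 4.2.** *For $X\in\mathcal B(C_p)$, the following are equivalent.*

1. *$X$ lies in the thick subcategory generated by $\mathbb S$ and $\mathbb S[C_p]$.*
2. *The map $X^{tC_p}\otimes(X^\vee)^{tC_p}\to(X\otimes X^\vee)^{tC_p}$ is an equivalence.*
3. *All exponents of $X$ are integral.*

*Proof.* By Theorem B(1), each condition says that $F_aX=0$ for all $a\notin\mathbb Z$. For (2), note that the map is the inclusion of the summand $a=0$ in (4.3). ∎

**Corollary 4.3.** *A $p$-complete $p$-cyclotomic spectrum $(X,\ \phi\colon X\to(X^{tC_p})^\wedge_p)$ is dualizable if and only if $X$ is finite and $\phi$ is an equivalence.*

*Proof.* By the criterion for lax equalizers in [KMS, §4], dualizability is equivalent to these two conditions together with condition (2) of Corollary 4.2. If $X$ is finite and $\phi$ is an equivalence, both inequalities in (4.1) are equalities. So all exponents are integral, and condition (2) holds. ∎

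## 5. Proof of Theorem C

Now $r=2$. Put $R_C=\bigoplus_nH^0(C,\pi^*\mathcal O(n))$, with the $n$th summand in degree $n|x_1|$. This is a finite free $S$-module, since vector bundles on $\mathbb P^1$ split. Write $M=M_C=H\otimes_SR_C$.

When working at a point $\ell\in\mathbb P^1(\mathbb F_p)$, we choose a basis of $V$ with $\ell=\{x_2=0\}$, and put $z=x_2/x_1$. For an $H$-module $N$, put
$$\widehat N_\ell=\lim_n\,(N/x_2^nN)[x_1^{-1}].$$
All limits of modules are taken degreewise.

### 5.1 The Steenrod action

The algebra $M[\Delta^{-1}]$ is étale over $B$. Unique lifting along nilpotent thickenings makes it a $D$-module, and hence a $B$–$A$-module with trivial second action.

By tameness, after a finite extension $k'/k$ the completion of $R_C$ at $\ell$ is a product of rings $k'[[z^{1/m}]][x_1^{\pm1}]$ with $p\nmid m$. By uniqueness of lifts, $\gamma^*$ multiplies $z^{1/m}$ by $(\gamma^*z/z)^{1/m}$, whose coefficients have no pole at $\ell$. Now $M$ consists of the elements of $M[\Delta^{-1}]$ with no pole at any $\ell$. So $M$ is $A$-stable.

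The same description shows that $k'\otimes\widehat M_\ell$ is a sum of modules $k'\otimes\widehat H_\ell z^{j/m}$ with $0\le j<m$. Put $E=\operatorname{End}_H(M)$. We conclude:

> **(5.1)** As an $A$-module, $\widehat E_\ell$ is a summand of a finite sum of modules $\widehat H_\ell z^a$ with $a\in\mathbb Z_{(p)}$ and $-1<a<1$.

### 5.2 Vanishing of obstructions

**Lemma 5.1.** *The groups $\operatorname{Ext}_A(k,\widehat E_\ell)$ and $\operatorname{Ext}_A(\Sigma^2E[\Delta^{-1}],k)$ lie in stems $\ge0$.*

*Proof.* Write $H=H_1\otimes H_2$ according to the chosen basis, and put $B_i=H_i[x_i^{-1}]$. Then
$$\widehat H_\ell z^a=\lim_n\ B_1x_1^{-a}\otimes(H_2/x_2^n)\,x_2^a.$$
The tower is surjective, and the second tensor factors are finite-dimensional. The residue pairing identifies $B_1x_1^{-a}$ with the graded dual of $\Sigma B_1x_1^a$. Hence
$$\operatorname{Ext}_A(k,B_1x_1^{-a})=\operatorname{Ext}_A(\Sigma B_1x_1^a,k).$$

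If $a\ne0$ in (5.1), then $a\notin\mathbb Z$, and this group vanishes by Proposition 2.2 and Lemma 4.1. Filtering the second factors and passing to the limit gives $\operatorname{Ext}_A(k,\widehat H_\ell z^a)=0$.

For $a=0$ we use the theorem of Lin and Gunawardena that $\operatorname{Res}\colon\Sigma B_1\to k$ induces an isomorphism on $\operatorname{Ext}_A(-,k)$ [LDMA, AGM]. Dually, $k\to B_1$ induces an isomorphism on $\operatorname{Ext}_A(k,-)$. By filtering and passing to the limit, so does $H_2\to\widehat H_\ell$. Now consider
$$0\to H_2\to B_2\to B_2/H_2\to0.$$
We have $\operatorname{Ext}_A(k,B_2)=\operatorname{Ext}_A(k,k)$, and $B_2/H_2$ lies in degrees $\le-1$. By (2.1), $\operatorname{Ext}_A(k,H_2)$ lies in stems $\ge0$. Together with (5.1), this proves the first assertion.

For the second, by Proposition 2.2 it suffices to show that $\int E[\Delta^{-1}]$ is concentrated in degree $-2$. It is spanned by the classes of elements $m=y_1y_2m_0$, where $m_0\in\operatorname{End}_S(R_C)[\Delta^{-1}]$ has degree $n|x_1|$ for some $n$. By uniqueness of étale lifts, the infinitesimal scaling $x_j\mapsto(1+\varepsilon)x_j$ multiplies $m$ by $(1+\varepsilon)^n$. That is,
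$$\sum_{\alpha\in\mathbb N^2}\varepsilon^{|\alpha|}x^\alpha\partial^\alpha m=(1+\varepsilon)^nm.$$
By (2.2), the class of the left side is $(1+\varepsilon)^{-2}[m]$. So $[m]=0$ unless $n=-2$, and in that case $m$ has degree $-2$. ∎

**Proposition 5.2.** *For large $d$, the module $M'=M^{\ge d}$ satisfies $\operatorname{Ext}^{s,t}_{H\#A}(M',M')=0$ whenever $t-s\le-2$.*

*Proof.* By (2.1), $\operatorname{Ext}(M',M/M')$ lies in stems $\ge1$. So it suffices to show that $\operatorname{Ext}(M',M)$ lies in stems $\ge-1$.

Let $\mathfrak m=(x_1,x_2)$. For an $H$–$A$-module $N$ that is finite free over $H$, local cohomology gives exact sequences of $H$–$A$-modules
$$0\to N/\Delta^n\to\bigoplus_\ell(N/x_2^n)[x_1^{-1}]\to H^2_{\mathfrak m}(\Delta^nN)\to H^2_{\mathfrak m}(N)\to0.$$
Here each summand is written in the coordinates chosen at $\ell$, and the middle map factors through $H^1_{\mathfrak m}(N/\Delta^n)$. All terms are degreewise finite-dimensional. So the limit over $n$ is an exact sequence
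$$0\to N\to\bigoplus_\ell\widehat N_\ell\to T(N)\to H^2_{\mathfrak m}(N)\to0,$$
where $T(N)=\lim_nH^2_{\mathfrak m}(\Delta^nN)$.

Take $N=M$, and call the last three terms $I^0,I^1,I^2$. It suffices to show that $\operatorname{Ext}(M',I^j)$ lies in stems $\ge j-1$ for each $j$.

The module $I^2$ is bounded above. So the case $j=2$ follows from (2.1) once $d$ is large.

On $\widehat M_\ell$ the element $x_1$ acts invertibly, and on $T(M)$ the element $\Delta$ does. Localization is exact and takes free modules to free modules, and inverting either element identifies $M'$ with $M$. Thus for $j=0,1$,
$$\operatorname{Ext}_{H\#A}(M',I^j)=\operatorname{Ext}_{H\#A}(M,I^j)=\operatorname{Ext}_A(k,\operatorname{Hom}_H(M,I^j)).$$
The last step uses that $M$ is free over $H$.

For $j=0$ the coefficient module is $\bigoplus_\ell\widehat E_\ell$. For $j=1$ it is $T(E)$. The trace and residue pairings identify $H^2_{\mathfrak m}(\Delta^nE)$ with the graded dual of $\Sigma^2\Delta^{-n}E$. Hence $T(E)$ is the graded dual of $\Sigma^2E[\Delta^{-1}]$, and
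$$\operatorname{Ext}_A(k,T(E))=\operatorname{Ext}_A(\Sigma^2E[\Delta^{-1}],k).$$
Both cases now follow from Lemma 5.1. ∎

### 5.3 Realization

We follow Toda's method [To]. Let $F_\bullet\to M'$ be a minimal free $H\#A$-resolution, and put $Z_s=\ker(F_s\to F_{s-1})$. For a bounded below free module $F$ of finite type, let $K(F)$ be the corresponding sum of shifts of $H\mathbb F_p$, with trivial action. Then $H^*_VK(F)=F$, and homotopy classes of equivariant maps $Y\to K(F)$ correspond to module maps $F\to H_V^*Y$.

Let $X_1$ be the fibre of $K(F_0)\to K(F_1)$. For $s=1$ there is an exact sequence
$$0\to M'\to H^*_VX_s\to\Sigma^{-s}Z_s\to0.$$
Suppose we have $X_s$ with such a sequence. Its extension class lies in $\operatorname{Ext}^{s+2,s}(M',M')$, which vanishes by Proposition 5.2. A splitting gives a map $\Sigma^{-s}F_{s+1}\to\Sigma^{-s}Z_s\to H^*_VX_s$, and hence a map $X_s\to K(\Sigma^{-s}F_{s+1})$. Let $X_{s+1}$ be its fibre.

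Then $X_{s+1}$ has the same kind of exact sequence. The map $H^*_VX_s\to H^*_VX_{s+1}$ is the identity on $M'$ and has image $M'$. So $\operatorname{colim}_sH_V^*X_s=M'$.

By minimality of the resolution, the $X_s$ are uniformly bounded below. Since $BV$ and $H\mathbb F_p$ have finite type, Borel homology commutes with the limit of this tower. The groups involved are degreewise finite. Thus $X=\lim_sX_s$ is a bounded below $p$-complete spectrum with $V$-action, and $H^*_VX\cong M'$.

It remains to see that $X$ is finite. The map $B\mathbb Z^2\to BV$ is a tower of two circle bundles, with Euler classes $x_1,x_2$, or their squares when $p=2$. By the Gysin sequences, $H^*(X_{h\mathbb Z^2})$ is a finitely generated $S$-module killed by powers of $x_1$ and $x_2$. So it is finite-dimensional.

Now suppose that $\mathbb Z$ acts on a spectrum $Y$ through $C_p$, with generator $g$, and that $H_*(Y_{h\mathbb Z})$ is finite-dimensional. By the Wang sequence, the kernel of $g-1$ on $H_*Y$ is finite-dimensional. Since $(g-1)^p=0$, so is $H_*Y$. Applying this twice shows that $X\in\mathcal B(V)$.

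### 5.4 Actions not built from invertible and induced ones

If $Y\in\mathcal B(V)$ is induced from a proper subgroup, then $M(Y)=0$. If $Y$ is invertible, then $M(Y)$ has rank one over $B$. So for every $Y$ in the thick subcategory that these objects generate, all composition factors of the $D$-module $M(Y)$ have rank one.

Choose a nonabelian group $\Pi$ of order prime to $p$ with two generators. By [SGA1, XIII], there is a connected étale $\Pi$-cover of $\mathbb P^1_{\bar k}\smallsetminus\{0,1,\infty\}$. It is tame and is defined over a finite field. Let $C$ be its smooth projective model over that field, regarded as a curve over $k$. Let $X$ be the corresponding object of $\mathcal B(V)$.

Extend scalars in $M(X)=M_C[\Delta^{-1}]$ to $\bar k$, and for odd $p$ pass to the common kernel of the $\partial/\partial y_j$. One summand of the result is the ring of functions on a connected $\Pi$-cover of $\operatorname{Spec}(\bar k\otimes S[\Delta^{-1}])$. After pullback to that cover, this summand becomes the constant $D$-module with fibre $\bar k[\Pi]$.

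Submodules of a constant $D$-module on a smooth connected variety are constant. So the $D$-submodules of this summand correspond to subrepresentations of $\bar k[\Pi]$. Since $\Pi$ is nonabelian of order prime to $p$, there is a composition factor of rank greater than one. Hence $X$ does not lie in the thick subcategory above. This completes the proof of Theorem C. ∎
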